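# The upper bound in the volume conjecture for closed braids with their axes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the union of an arbitrary closed braid and its axis. We prove that the exponential growth rates of the Kashaev invariants and of the Turaev–Viro invariants of $L$ are at most the volume of its complement, with the constant predicted by the volume conjectures. This follows from a stronger statement: the spectral radius of any braid in the colored Jones representations is bounded in the same way by the volume of its mapping torus.

## 1. Introduction

For a compact 3-manifold $M$ with toroidal boundary put $\operatorname{Vol}(M)=v_3\|M\|$, where $\|M\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. For hyperbolic $M$ this is the hyperbolic volume. For a link $L$, let $\operatorname{Vol}(L)$ be the volume of its exterior. The volume conjectures of Kashaev–Murakami–Murakami [K, MM] and Chen–Yang [CY] predict that, for hyperbolic $L$,
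$$\frac{2\pi}{N}\log|\langle L\rangle_N|\to\operatorname{Vol}(L),\qquad \frac{2\pi}{r}\log TV_r(L)\to \operatorname{Vol}(L).$$
Here $\langle L\rangle_N$ is the Kashaev invariant, and $TV_r(L)$ is the Turaev–Viro invariant of the exterior at $e^{2\pi i/r}$, for odd $r$.

The potential functions of Yokota [Yok], Cho–Murakami [CM] and Yoon [Yoo] explain this prediction. Their critical points are representations of the link group, and their critical values are complex volumes. The missing step is to show that critical values control the quantum invariants. Neither inequality is known in general.

**Previous results.** The conjectures have been proved for special examples and families, by analysing explicit formulas. These include small knots [O], the Borromean rings [GL], and, for Chen–Yang, fundamental shadow links [BDKY] and certain of their fillings [S, MWYY]. The general upper bounds I know of do not give the conjectured value:

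- Garoufalidis and Lê [GL] bound the Kashaev growth rate of a $c$-crossing knot by $v_8(c-2)$, where $v_8$ is the volume of the regular ideal octahedron.
- Detcherry and Kalfagianni [DK] bound the Turaev–Viro growth rate by a very large universal constant times the volume.
- Ito [I] bounds the spectral radii of colored Jones representations by the entropy of the braid.

**New results.**

**Theorem A.** *Let $\beta$ be any braid, $\hat\beta$ its closure, and $L$ the union of $\hat\beta$ and its axis. Then*
$$\limsup_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|\le \operatorname{Vol}(L),\qquad \limsup_{r\to\infty,\ r\text{ odd}}\frac{2\pi}{r}\log TV_r(L)\le \operatorname{Vol}(L).$$
*Both growth rates of $\hat\beta$ are also at most $\operatorname{Vol}(L)$.*

Thus adding one unknotted component to any link produces a link that satisfies the upper half of both conjectures.

The exterior of $L$ is the mapping torus $M_\beta$ of $\beta$. Let $V_d$ be the $(d+1)$-dimensional representation of quantum $\mathfrak{sl}_2$, and let $q$ be the Jones variable.

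**Theorem B.** *Fix an $n$-braid $\beta$, a number $R>0$ and $\nu\in\mathbb C$. Let $\rho_N(\nu)$ be the largest spectral radius of $\beta$ on $V_{d_1}\otimes\dots\otimes V_{d_n}$ at $q=e^{2\pi i/(N+\nu)}$, over all $\beta$-invariant colorings with $d_j\le RN$. Then*
$$\limsup_{N\to\infty}\frac{2\pi}{N}\log\rho_N(\nu)\le\operatorname{Vol}(M_\beta).$$

**Corollary C.** *Let $\beta$ be pseudo-Anosov, and let $L_k$ be the closure of $\beta$ with $k$ full twists added. Both growth rates of $L_k$ are at most $\operatorname{Vol}(L_k)+O(k^{-2})$.*

Indeed, full twists do not change $M_\beta$, and $\operatorname{Vol}(L_k)=\operatorname{Vol}(M_\beta)-O(k^{-2})$ by [NZ].

I do not prove the matching lower bound. For a link without a braid axis, in particular for a hyperbolic knot, the bound obtained is the volume after adding an axis, which in general exceeds the conjectured value.

**Method.** We replace the potential function by the action of the Schlesinger isomonodromy system, which is the classical limit of the Knizhnik–Zamolodchikov (KZ) equation [R, H]. Schlesinger solutions have poles where the underlying bundle becomes nontrivial. Sections 3 and 4 extend both systems across these poles, giving an explicit version of the picture in [BF].

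Section 5 bounds KZ monodromy by classical actions. It sums over $N$, as in [G], and continues the resulting series analytically using microlocal sheaf theory, in the spirit of [T, GT]. Section 6 bounds the actions by Gromov–Thurston straightening.

The argument needs neither a geometric triangulation nor nondegenerate critical points. We apply it to $\beta^m$, so that boundary errors disappear as $m\to\infty$.

## 2. Reduction to the KZ equation

We may assume $n\ge2$. Realize the classical module $V_d$ as the homogeneous polynomials of degree $d$ on $\mathbb C^2$. On the space $\mathrm{Conf}$ of $n$ distinct ordered points of $\mathbb C$, the KZ equation for $f(v_1,\dots,v_n;z)$ is
$$\kappa\,\partial_{z_i}f=\sum_{j\ne i}\frac{\Omega_{ij}f}{z_i-z_j},\qquad \Omega_{ij}=\sum_{a,b}v_i^av_j^b\,\partial_{v_j^a}\partial_{v_i^b}.\tag{2.1}$$

By the Drinfeld–Kohno theorem [Kas, Ch. XIX], for generic $\kappa$ the monodromy of a pure braid is conjugate to its $R$-matrix action at $q=e^{2\pi i/\kappa}$, up to a scalar $q^c$ with $c$ real and $c=O(\max d_j^2)$. By continuity the spectra correspond for every $\kappa\neq0$.

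Take $\kappa=N+\nu$ and $d_j=O(N)$. Then $|q^{c}|^{\pm1}$ is bounded. We use the $L^2$ norm on $\{|v_j|=1\}$, which agrees with the sup norm up to powers of $N$. Since $\|\Omega_{ij}\|=O(N^2)$, Gronwall's inequality gives
$$\|\text{transport along a path of length }\ell\|\le e^{C N\ell}\tag{2.2}$$
on compact subsets of $\mathrm{Conf}$, uniformly for bounded $\nu$ and large $N$.

Sections 3–6 prove the following.

**Theorem 2.1.** *Fix a pure braid $\beta$, $\nu\in\mathbb C$, an integer $\theta\geq1$ and $\epsilon_j\in\{0,1\}$. Let $U_N$ be the monodromy of (2.1) along $\beta$ for $\kappa=N+\nu$ and $d_j=\theta N+\epsilon_j$. For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $m$,*
$$\limsup_{N\to\infty}\frac{2\pi}N\log\|U_N^m\|\le m(\operatorname{Vol}(M_\beta)+\varepsilon)+C_\varepsilon .$$

*Proof of Theorem B.* Both sides are multiplied by $k$ when $\beta$ is replaced by $\beta^k$, so we may assume $\beta$ is pure. The spectral radius of $U_N$ is at most $\|U_N^m\|^{1/m}$. Letting $m\to\infty$ and then $\varepsilon\to0$ proves the bound for the colors in Theorem 2.1.

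Now take $\theta\ge R$. For generic $q$, each $V_d$ with $d\le RN$ is a summand of $V_{\theta N}\otimes V_{\theta N}$ or of $V_{\theta N}\otimes V_{\theta N+1}$. So each eigenvalue of $\beta$ is an eigenvalue of its 2-cable $\beta^{(2)}$ in one of $2^n$ colorings already treated. By continuity this holds for all $q$. Finally, $M_{\beta^{(2)}}$ is obtained from $M_\beta$ by attaching Seifert pieces along incompressible tori, so it has the same volume [Gr, B+]. ∎

*Proof of Theorem A.* Put $[k]=\sin(\pi k/\kappa)/\sin(\pi/\kappa)$. Let $t_d$ be the trace of $\beta$ on the weight $d$ subspace of $\bigotimes V_{d_j}$. For generic $q$, its trace on the multiplicity space of $V_d$ is $t_d-t_{d+2}$. If the axis is colored by $V_{e-1}$, the unnormalized colored Jones polynomial of $L$ is therefore
$$J=q^{c}\sum_{d\ge0}[e(d+1)]\,(t_d-t_{d+2}),$$
where $c$ is a framing correction. The case $e=1$ gives the invariant of $\hat\beta$. For colors of size $O(N)$ we get $|J|\le N^{O(1)}\rho_N(\nu)$, uniformly for $|\nu|\le1$.

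For $r=2N+1$, [DKY] expresses $TV_r$ as $r^{-1}\sin^2(2\pi/r)\sum|J|^2$ times a constant. The sum runs over colors of dimension at most $N$, at $q=e^{4\pi i/r}$. Theorem B with $\nu=\frac12$ gives the Turaev–Viro bounds.

By [MM], the Kashaev invariant is, up to a phase, the value at $\nu=0$ of the holomorphic function $J/[N]$, with all colors $N$-dimensional. On the circle $|\nu|=\frac12$ we have $|[N]|\to\frac12$. By subharmonicity, the logarithm of the absolute value of the invariant is at most $O(\log N)$ plus the mean of $\log\rho_N(\nu)$ over this circle. By (2.2), $N^{-1}\log\rho_N(\nu)$ is uniformly bounded above. Fatou's lemma and Theorem B finish the proof. ∎

## 3. An extension of the KZ equation

Let $W\supset W_0$ be the spaces of $\mathbb C^2$-valued polynomials in $x$ of degree at most $n$ and at most $n-1$. Let $\pi:W\to\mathbb C^2$ take the coefficient of $x^n$. Put
$$Y=\operatorname{Hom}(W_0,W)\times W^n\ni y=(C,w_1,\dots,w_n),\qquad P(z)=z-C:W_0\to W .$$
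Let $C_0$ be multiplication by $x$, and let $Q=\{b\in GL(W):\pi b=\pi\}$. The group $K=(Q\times(\mathbb C^*)^n)\ltimes W_0^n$ acts on $Y\times\mathrm{Conf}$ by
$$(C,w_j)\mapsto(bCb^{-1},bw_j),\qquad w_j\mapsto\lambda_jw_j,\qquad w_j\mapsto w_j+P(z_j)g_j .$$
We call transformations of the last kind *shifts*.

Let $\Delta(C)$ be the determinant of the linear map $\phi\mapsto\phi P$ from $W^*[z]_{\le n-1}$ to $W_0^*[z]_{\le n}$. Both spaces have dimension $2n(n+1)$. For $C=C_0$, a nonzero polynomial $\phi$ with $\phi P=0$ factors through evaluation at $z$, and so has degree at least $n$. We can therefore normalize $\Delta(C_0)=1$.

**Lemma 3.1.** *$\Delta(C)\neq0$ if and only if $C=bC_0b^{-1}$ with $b\in Q$. The element $b$ is unique and is a regular function on $\{\Delta\ne0\}$, and $\Delta=1/\det b$.*

*Proof.* Conjugation by $b$ multiplies $\Delta$ by $(\det b)^n(\det b)^{-n-1}$.

If $\Delta(C)\ne0$, there is a unique polynomial $\Phi(z)=z^n\pi+\dots$ with values in $\operatorname{Hom}(W,\mathbb C^2)$ such that $\Phi P=0$. The map $a:W\to W$, $w\mapsto\Phi(x)w$, satisfies $\pi a=\pi$ and $aC=C_0a$. Its kernel is a $C$-invariant subspace of $W_0$. An eigenvector in it would be killed by some $P(z_0)$, contradicting the surjectivity of $\phi\mapsto\phi P$. So $b=a^{-1}$ works. Uniqueness of $b$ follows from that of $\Phi$. ∎

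On $\{\Delta\ne0\}$ we obtain coordinates $(b,v_j,g_j)$, depending on $z$:
$$C=bC_0b^{-1},\qquad w_j=b\big(v_j+(z_j-x)g_j\big),\qquad v_j\in\mathbb C^2,\ g_j\in W_0 .$$
In these coordinates the action of $K$ does not depend on $z$. Let $Y^\circ$ be the set where $\Delta\neq0$ and all $v_j\ne0$. The $K$-orbits in $Y^\circ$ are the fibers of the map $([v_j]):Y^\circ\to(\mathbb P^1)^n$.

For a solution $f$ of (2.1), put
$$F=\Delta^{\kappa-2}f(v;z).$$
It satisfies the first-order equations which say that
$$K\text{ acts on }F\text{ by }(\det b)^{2-\kappa}\textstyle\prod_j\lambda_j^{d_j}.\tag{3.1}$$

Let $\Omega^W_{ij}$ be given by the formula for $\Omega_{ij}$ with $w$ in place of $v$. Let $e_{l,c}=x^le_c$, for $l<n$ and $c=1,2$, be the standard basis of $W_0$, with dual basis $e^{l,c}$. Define $T_iF$ as the sum over $l,c$ of the second derivative of $F$ in the two directions $\delta C=w_i\otimes e^{l,c}$ and $\delta w_i=e_{l,c}$.

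**Lemma 3.2.** *$F$ satisfies*
$$\kappa\,\partial_{z_i}F=\sum_{j\ne i}\frac{\Omega^W_{ij}F}{z_i-z_j}+T_iF.\tag{3.2}$$

The coefficients of (3.1) and (3.2) are regular on all of $Y$, including $\{\Delta=0\}$. This is the purpose of the construction.

*Proof.* The equation is $Q$-invariant, so take $C=C_0$. There $F=f(w_1(z_1),\dots,w_n(z_n);z)$. Put $u=w_i$, and define elements of $\operatorname{Lie}Q=\operatorname{Hom}(W,W_0)$ by
$$X^c_a(g)=\frac{u(a)g^c(x)-u(x)g^c(a)}{x-a}=\sum_{l<n}a^lX^{l,c}(g).$$
Then $X_a^c(xg)-xX^c_a(g)=u\,g^c(a)$, so $[X^{l,c},C_0]=u\otimes e^{l,c}$. Also
$$\operatorname{tr}X_a^c=-(u^c)'(a),\qquad\sum_{l,c}X^{l,c}(e_{l,c})=-2u'.$$
To check either identity, split $u(a)x^l-u(x)a^l$ into a multiple of $u(x)-u(a)$ and a multiple of $x^l-a^l$, so that the latter contributes nothing for degree reasons.

By (3.1), the derivative of $F$ in the direction $\delta C=[X,C_0]$ is
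$$(2-\kappa)(\operatorname{tr}X)F-\sum_j(Xw_j)\cdot\partial_{w_j}F.$$
Hold $X=X^{l,c}$ fixed, differentiate in the direction $\delta w_i=e_{l,c}$, and sum. This gives
$$T_iF=\big((\kappa-2)+2\big)\,u'(z_i)\cdot\partial_{v_i}f-\sum_{j,c}(X^c_{z_i}w_j)(z_j)\cdot\partial_{v_j}\partial_{v_i^c}f .$$
The term $j=i$ vanishes, because its coefficients are antisymmetric in the two derivative indices. The term $j\ne i$, including its sign, equals $(\Omega_{ij}f-\Omega_{ij}^WF)/(z_i-z_j)$. Since $\partial_{z_i}F=\partial_{z_i}f+u'(z_i)\cdot\partial_{v_i}f$, equation (3.2) follows from (2.1). ∎

## 4. The classical system

### 4.1. Connections

We identify complex covectors with their real parts. Write a covector on $Y\times \mathrm{Conf}$ as $\xi+\sum\zeta_jdz_j$, where
$$\xi=\operatorname{tr}(\Pi\,dC)+\sum p_j\,dw_j,\qquad\Pi\in\operatorname{Hom}(W,W_0),\quad p_j\in W^*.$$
Let $\mu$ be the moment map of $K$ on $T^*Y$; it depends on $z$. On $Y^\circ$ put
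$$\psi=\log|\Delta|+\theta\sum_j\log|v_j| .$$
Each element of $K$ changes $\psi$ by a constant. This defines a character $\chi$ of $\operatorname{Lie}K$. The equation $\mu=\chi$ reads
$$\Big(1+C\Pi-\Pi C+\sum w_jp_j\Big)\Big|_{W_0}=0,\qquad p_jP(z_j)=0,\qquad p_jw_j=\theta.\tag{4.1}$$

Put $R(z)=\Pi+\sum_jw_jp_j/(z-z_j)$. Then (4.1) gives
$$(\partial_z+R)\circ P=P\circ(\partial_z+\Pi).$$

Suppose $P(z)$ is injective for every $z\in\mathbb C$. Then
$$E=\operatorname{coker}\big(P:\mathcal O(-1)\otimes W_0\to\mathcal O\otimes W\big)$$
is a bundle of rank $2$ and degree $2n$ on $\mathbb P^1$. We have $H^0(E)=W$, and $\pi$ identifies $E_\infty$ with $\mathbb C^2$. The space $W_0$ consists of the sections vanishing at $\infty$, and $C$ multiplies them by $z$.

The operator $d+R\,dz$ induces a connection $\nabla$ on $E$. It has logarithmic poles at the $z_j$, with residues of rank one and trace $\theta$. It is also logarithmic at $\infty$, because $\Pi$ takes values in $W_0$.

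Call a rank $2$ bundle of degree $2n$, with such a connection and a frame at $\infty$, *admissible* if every $\nabla$-invariant line subbundle has degree at most $n$. Let $\Sigma\subset T^*Y\times\mathrm{Conf}$ be the set of solutions of (4.1) for which $P$ is everywhere injective and the connection is admissible.

Over $Y^\circ$, the map $w\mapsto(b^{-1}w)(z)$ identifies $E$ with $\mathcal O(n)^2$. So every solution of (4.1) over $Y^\circ$ lies in $\Sigma$.

**Lemma 4.1.** *The $K$-orbits in $\Sigma$ correspond bijectively to isomorphism classes of admissible connections. A smooth path of admissible connections is represented by a continuous path in $\Sigma$.*

*Proof.* Let $E\cong\mathcal O(n+l)\oplus\mathcal O(n-l)$ be admissible. If $l>0$, the first summand is not invariant. Then $\nabla$ gives a nonzero map $\mathcal O(n+l)\to\mathcal O(n-l)\otimes\mathcal O(n-1)$, so $2l\le n-1$. Hence $E$ is globally generated and $H^1(E(-1))=H^1(E)=0$.

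Identify $H^0(E)$ with $W$ compatibly with the frame, and let $C$ be multiplication by $z$. Write the residue at $z_j$ as $w_jp_j$, with $w_j\in W$ and with $p_j$ factoring through $E_{z_j}$. These choices are unique up to $K$, and they can be made continuously along a path.

The map $\Pi$ is then forced:
$$\Pi w=\nabla_{\partial_z}w-\sum_jw_j\,p_j(w)/(z-z_j).$$
The right side is a holomorphic section vanishing at $\infty$. Since $d+R\,dz$ induces $\nabla$, the constant operator in the first equation of (4.1) takes values in $\operatorname{im}P(z)$ for every $z$. It is therefore zero. ∎

**Lemma 4.2.** *Let $x_r\in T^*Y\times\mathrm{Conf}$ and $k_r\in K$. If $x_r$ and $k_rx_r$ both converge to points of $\Sigma$, then $k_r$ has a convergent subsequence.*

*Proof.* Write $k$ as $b$, followed by shifts $g_j$, followed by scalings $u_j^{-1}$. The relation $x'=kx$ reads
$$C'b=bC,\quad u_jw_j'=bw_j+P'(z_j)g_j,\quad p_j'b=u_jp_j,\quad\Pi'b=b\Pi+\sum g_jp_j .$$
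These equations are linear in $(b,u,g)$.

Suppose these tuples are unbounded. Normalizing and passing to a limit gives a nonzero solution $(b,u,g)$ relating two points of $\Sigma$, with $\pi b=0$. Here $b\neq0$, since $b=0$ forces $u=0$ and then $g=0$.

So $b$ induces a nonzero map $E\to E'$ vanishing at $\infty$. This map is flat, because
$$R'b-bR=\sum_jP'(z)g_jp_j/(z-z_j).$$
Its determinant is a section of a trivial bundle and vanishes at $\infty$, so the map has rank one. Its kernel is an invariant line subbundle, of degree at most $n$. Because of the zero at $\infty$, the saturation of its image has degree at least $n+1$. This contradicts the admissibility of $E'$.

Thus the tuples are bounded. The same holds for $k_r^{-1}$, which proves the lemma. ∎

### 4.2. Trajectories

The symbol of the right side of (3.2) is
$$H_i=p_iR_iw_i,\qquad R_i=\Pi+\sum_{j\ne i}\frac{w_jp_j}{z_i-z_j}.$$
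A shift $g$ of $w_j$ replaces $\Pi$ by $\Pi+gp_j$ and $\zeta_j$ by $\zeta_j-p_jg$. By (4.1), it replaces $H_j$ by $H_j-p_jg$ and fixes the other $H_i$. Hence $\zeta_i-H_i$ is $K$-invariant on $\{\mu=\chi\}$.

Hamilton's equations for $\zeta_i-H_i$, with $j\neq i$, are
$$\dot C=-w_ip_i,\quad\dot\Pi=0,\quad\dot w_j=\frac{w_ip_iw_j}{z_j-z_i},\quad\dot p_j=-\frac{p_jw_ip_i}{z_j-z_i},\quad\dot w_i=-R_iw_i,\quad\dot p_i=p_iR_i .$$
Together with (4.1), they imply that the connection
$$d+\sum_jw_jp_j\,d\log(z-z_j)+\Pi\,dz\tag{4.2}$$
is flat and preserves $\operatorname{im}P$. It induces a flat connection on the family of bundles $E$, and the frame at $\infty$ is parallel.

Represent $\beta$ by a real-analytic loop. Let $z(t)$, $t\in\mathbb R$, be a smooth monotone parametrization of its $m$-th power that is constant near $(-\infty,0]$ and near $[1,\infty)$. From now on we pull everything back by $z(t)$. On $T^*(Y\times\mathbb R)$, with $\zeta$ dual to $t$, put
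$$\Xi=\zeta-\operatorname{Re}\sum_i\dot z_iH_i .$$
A *trajectory* is a path in $\Sigma$ that is locally an integral curve of $\Xi$, up to a $t$-dependent element of $K$.

Trajectories are isomonodromic in the following sense. Choose an isotopy of $\mathbb P^1$ that follows each $z_j(t)$ by a translation nearby and is the identity near $\infty$. Parallel transport of (4.2) along it identifies the framed smooth bundles with connection at all times. Only the complex structure of the sphere changes, away from the poles. The holomorphic structure of $E$ is the $(0,1)$-part of $\nabla$.

This description makes sense for all $t$, and it preserves the degrees of invariant subbundles. By Lemma 4.1, every point of $\Sigma$ therefore lies on a continuous path $x(t)\in\Sigma$, $0\le t\le1$, that represents its isomonodromic deformation.

Let $\mathrm{Her}_t\subset\Sigma$ be the graph of $d\psi$ over $Y^\circ$ at time $t$. It is $K$-invariant, and its points have the Hermitian residues $\theta v_jv_j^*/|v_j|^2$. A *chord* is a trajectory from $\mathrm{Her}_0$ to $\mathrm{Her}_1$. Its *action* is
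$$\mathfrak a=\int_0^1\Big(\langle\xi,\dot y\rangle+\operatorname{Re}\sum\dot z_iH_i\Big)dt-\psi(y(1))+\psi(y(0)).$$
Since $\mu=\chi$ along a chord, $t$-dependent elements of $K$ do not change $\mathfrak a$.

### 4.3. Cutting off the flow

Put
$$\varrho=|b-1|^2+\sum|g_j|^2+\sum(\log|v_j|)^2,\qquad B_t=\{\varrho<\tfrac14\}\Subset Y^\circ,$$
using the Hilbert–Schmidt norm for $b-1$. On $\partial B_t$ we have $\mu(d\varrho)\ne0$. Define $\Lambda\subset T^*Y$ at time $1$ by
$$\Lambda=\{d\psi(y):y\in\overline{B_1}\}\cup\{d\psi(y)+\lambda\,d\varrho(y):y\in\partial B_1,\ \lambda\ge0\}.$$

**Lemma 4.3.** *There is a smooth Hamiltonian $h_t$ on $T^*Y$, zero for $t\notin[0,1]$, with the following properties.*

1. *Outside a compact set, $h_t=-\langle\xi,Z_t\rangle$, where $Z_t$ is a compactly supported vector field whose flow carries $B_1$ to $B_t$.*
2. *Suppose an orbit of $\zeta-h_t$ lies in $\Lambda$ at time $1$ and meets $\{\mu=\chi\}$ at some time. Then it is a trajectory ending in $\mathrm{Her}_1$, and $h_t=\operatorname{Re}\sum\dot z_iH_i$ along it.*

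*Proof. Step 1: an invariant extension of $\Xi$.* Let $\mathcal K\subset\Sigma$ be compact. By Lemma 4.2 it has a neighborhood $\mathcal U$ in $T^*Y\times\mathbb R$ such that $\{k:k\mathcal U\cap\mathcal U\ne\emptyset\}$ is relatively compact. Take $\phi\in C_c^\infty(\mathcal U)$ with $\phi\geq0$, and $\phi>0$ on $\mathcal K$. Using right Haar measure, put
$$\Xi^1(x)=\frac{\int_K\phi(kx)\,\Xi(kx)\,dk}{\int_K\phi(kx)\,dk}.$$
This is defined and $K$-invariant near $K\mathcal K$. It has the form $\zeta-h_t^1$, and it equals $\Xi$ on $\{\mu=\chi\}$.

Stabilizers of points of $\Sigma$ are compact by Lemma 4.2. They are also complex linear algebraic groups, so they are finite. Thus $\mu$ is a submersion near $\Sigma$. On $\{\mu=\chi\}$ near $\Sigma$, the vector fields of $\Xi^1$ and $\Xi$ therefore differ by a field tangent to the $K$-orbits. So orbits of $\Xi^1$ starting in $\Sigma$ are trajectories for a short time.

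If $K\mathcal K$ contains an isomonodromic path $x(t)$, this short time is uniform along $x(t)$. By $K$-invariance, the orbit through any $x(t_0)$ then exists on all of $[0,1]$ and stays in $K\cdot x(t)$.

Let $\mathcal C$ be the compact set $\{d\psi(y):y\in\overline{B_t},\ 0\le t\le1\}$. Apply the construction to the isomonodromic path through one point of $\mathcal C$. Orbits through nearby points of $\mathcal C$ also exist on $[0,1]$ and are trajectories, and they sweep out a compact subset of $\Sigma$. Cover $\mathcal C$ by finitely many such neighborhoods, and let $\mathcal K$ be the union of the resulting sets. For this $\mathcal K$, all orbits of $\Xi^1$ starting near $\mathcal C$ exist on $[0,1]$, and those starting on $\mathcal C$ are trajectories.

*Step 2: interpolation.* Let $\partial_t+Z_t$ be the vector field on $Y^\circ$ that keeps $(b,v,g)$ fixed. The function $\Xi^0=\zeta+\langle\xi,Z_t\rangle$ is $K$-invariant.

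Put $\mathcal J=|\mu-\chi|^2$, for a Euclidean norm. This function is proper on $\Lambda$, and vanishes there exactly on $d\psi(\overline{B_1})$. Let $\eta_0:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $\delta>0$, set
$$\Xi'=\eta\,\Xi^1+(1-\eta)\,\Xi^0,\qquad\eta=\eta_0\Big(\frac{2-3\mathcal J/\delta-t}{\delta}\Big).$$
Since $\Xi^0$, $\Xi^1$ and $t$ Poisson-commute with $\mu$, the flow of $\Xi'$ conserves $\mathcal J$. For $0\le t\le1$, it is the flow of $\Xi^1$ where $\mathcal J=0$, and the flow of $\Xi^0$ where $\mathcal J\ge\delta$.

We check that the orbit through a point of $\Lambda\cap\{\mathcal J\le\delta\}$ exists back to $t=0$. First replace $\mathcal J$ in $\eta$ by its initial value. The orbit $x(t)$ of this $K$-invariant system follows $\Xi^0$, then a convex combination of the two vector fields for time at most $\delta$, and then $\Xi^1$. For small $\delta$, the first two stages stay near $\mathcal C$. So the third stage exists by Step 1.

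The true vector field has an extra term: $(\Xi^1-\Xi^0)\,\partial\eta/\partial\mathcal J$ times the Hamiltonian field of $\mathcal J$. That field is generated by an element of $\operatorname{Lie}K$ of norm $2\sqrt{\mathcal J}$. Hence the true orbit is $k(t)x(t)$, where $k$ solves an ODE with $\dot kk^{-1}$ bounded. It exists on $[0,1]$.

*Step 3: compact support.* Cut off $Z_t$ outside a neighborhood of $\overline{B_t}$. Write $\Xi'=\zeta+\langle\xi,Z_t\rangle-h'_t$. Multiply $h'_t$ by a bump function that is supported in its domain and equals $1$ near the compact set swept out by $\Lambda\cap\{\mathcal J\le\delta\}$. This does not change the orbits through $\Lambda$, and it gives (1). Conservation of $\mathcal J$ gives (2). ∎

## 5. Growth is bounded by action

**Proposition 5.1.** *If every chord has $\mathfrak a\le a_0$, then $\limsup_N N^{-1}\log\|U_N^m\|\le a_0$.*

We work with bounded complexes of sheaves of $\mathbb C$-vector spaces and their microsupports $SS$, as in [KS]. For an open set $\{\phi<0\}$ with smooth boundary, the nonzero covectors in $SS(\mathbb C_{\{\phi<0\}})$ are the positive multiples of $d\phi$ along the boundary. Covectors on $Y\times\mathbb R_t\times\mathbb R_s$ are written $(\xi,\zeta,\sigma)$.

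### 5.1. The solution sheaf

For each large $N$, choose a solution $f_N$ of (2.1) along $z(t)$ that has norm $1$ at $t=0$ and norm $\|U_N^m\|$ at $t=1$. Put
$$G=\sum_N\omega^NF_N .$$
Where it converges, $G$ solves (3.1) and (3.2) with $N$ replaced by $\omega\partial_\omega$. These equations define a coherent $\mathcal D$-module $\mathcal M$ on $Y\times\mathrm{Conf}\times\mathbb C^*$. The microsupport of $R\mathcal Hom_{\mathcal D}(\mathcal M,\mathcal O)$ lies in the common zero set of their principal symbols [KS, 11.3.3].

Push this complex forward under the proper map $\omega\mapsto s=\log|\omega|$, and pull it back along $z(t)$. Call the result $\mathcal F$. It has no cohomology in negative degrees, and $H^0\mathcal F$ consists of germs of solutions. Every covector in $SS(\mathcal F)$ satisfies
$$\mu(y,\xi)=\sigma\chi,\qquad\text{and}\qquad\zeta=\sigma\operatorname{Re}\sum\dot z_iH_i(y,\xi/\sigma)\ \text{ if }\sigma\ne0.\tag{5.1}$$
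This follows from [KS, 5.4.4 and 6.4.4]. The inverse image estimate allows limits of covectors with unbounded $\zeta_i$. When $\sigma\ne0$ these do not occur, because $\sigma\zeta_i=H_i(y,\xi)$.

By (2.2), $G$ has the following two properties.

- For some $s_0$, it is a section of $H^0\mathcal F$ on $\{y\in B_t,\ s<s_0\}$, for all $t$. We use the branch of $\Delta^\nu$ that equals $1$ at $b=1$.
- For $t<0$, it is a multivalued section on $D=\{y\in Y^\circ,\ s+\psi<0\}$.

Let $\mathcal L$ be the extension by zero of the rank one local system on $D$ spanned by the branches of $\Delta^\nu$. The second property gives a morphism $\mathcal L\to\mathcal F$ over $t<0$.

**Lemma 5.2.** *If $(y,t,s;\xi,\zeta,1)\in SS(\mathcal L)$ and $(y,\xi)\in\Sigma$, then $(y,\xi)\in\mathrm{Her}_0$ and $s=-\psi(y)$.*

*Proof.* By (4.1), $w_j\notin\operatorname{im}P(z_j)$. At points of $Y^\circ$ near $y$, it follows that $|v_j|\ge\mathrm{const}/|b|$. By Lemma 3.1, $|b|$ is bounded by a constant times a power of $1/|\Delta|$. Hence, near $y$, the function $\psi+\varepsilon|\Delta|^{-2}$ tends to $+\infty$ along $\{\Delta=0\}$, for each $\varepsilon>0$.

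The sheaf $\mathcal L$ is the increasing union of its subsheaves carried by the open sets $\{s+\psi+\varepsilon|\Delta|^{-2}<0\}$. Its microsupport lies in the closure of the union of theirs ([KS, Ex. V.7], [GV, §3]). So $(y,\xi)$ is a limit of covectors $d\psi-e_r\,d\log|\Delta|$ over $Y^\circ$, with $e_r>0$.

Let $K$ act on $s$ by the translations that preserve $s+\psi$. Then $\mathcal L$ is locally constant along $K$-orbits, which agrees with $\mu(y,\xi)=\chi$. This equation forces $e_r\to0$.

The forms $d\psi$ and $d\log|\Delta|$ are $K$-invariant, so we can translate the approximating covectors to lie over $\overline{B_0}$. A subsequence of the translates converges to a point of $\mathrm{Her}_0$. Lemma 4.2 gives $(y,\xi)\in\mathrm{Her}_0$. In particular $y\in Y^\circ$, and then $s=-\psi(y)$. ∎

### 5.2. The test sheaf

Let $\mathcal A_1=\mathbb C_{\{y\in B_1,\ s+\psi<0\}}$. Its microsupport has $\sigma\ge0$. The part with $\sigma=1$ is $\Lambda$, placed at height $s=-\psi$. The nonzero covectors with $\sigma=0$ are positive multiples of $d\varrho$ over $\partial B_1$.

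By Lemma 4.3(1), $\hat h_t=\sigma h_t(y,\xi/\sigma)$ extends to a smooth homogeneous Hamiltonian off the zero section of $T^*(Y\times\mathbb R_s)$. Its flow is complete. The theorem of Guillermou–Kashiwara–Schapira [GKS, §3] then gives a complex $\mathcal A$ on $Y\times\mathbb R_t\times\mathbb R_s$ with two properties:

- It restricts to $\mathcal A_1$ at $t=1$.
- Off the zero section, its microsupport lies in the union of the orbits of $\zeta-\hat h_t$ through $SS(\mathcal A_1)$, inside $\{\zeta=\hat h_t\}$.

Along these orbits $y$ is bounded, and $s$ changes by a bounded amount. So, by [KS, 5.4.5], there is $s_1$ such that $\mathcal A$ vanishes for $s\ge s_1$ and for large $y$, and equals $\mathbb C_{\{y\in B_t\}}$ for $s<-s_1$.

Write $\mathcal A^c$ for the translate of $\mathcal A$ by $c$ in $s$. Write $*$ for convolution in $s$ with proper supports. Since $\sigma\ge0$ on $SS(\mathcal A)$ and the support of $\mathcal A$ is bounded above, the microlocal Morse lemma [KS, 5.4.19] gives $\mathcal A*\mathbb C_{(-\infty,c]}=0$. Hence $\mathcal A^c\cong\mathcal A*\mathbb C_{(-\infty,c)}[1]$. For $c'\le c$ we obtain a distinguished triangle
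$$\mathcal A^{c'}\to\mathcal A^c\to\mathcal B_{c',c}:=\mathcal A*\mathbb C_{[c',c)}[1].\tag{5.2}$$
For $t\ge1$, the first map is the natural inclusion.

Convolving with $\mathbb C_{\{c'\le u<c\}}$ assembles the $\mathcal B_{c',c}$ into one complex $\mathcal B$ with parameters $(c',c)\in\mathbb R^2$. It vanishes where $c<c'$. Its support is proper over $\mathbb R^3_{t,c',c}$, because a half-open interval has zero compactly supported cohomology.

For an open interval $I$ and a complex $\mathcal E$ on $Y\times I\times\mathbb R_s$, let $\mathcal G(\mathcal E)$ be the direct image of $R\mathcal Hom(\mathcal B,\mathcal E)$ on $I\times\mathbb R^2_{c',c}$. Its $!$-restriction to $I\times\{(c',c)\}$ computes $R\mathrm{Hom}(\mathcal B_{c',c},\mathcal E)$ over subintervals of $I$, up to a fixed shift.

**Lemma 5.3.** *Suppose $SS(\mathcal E)$ contains no covector with $y\in\partial B_t$, $\xi\in\mathbb R_{>0}\,d\varrho$ and $\sigma=0$. Let $(t,c',c;\zeta,\sigma',\sigma'')\in SS(\mathcal G(\mathcal E))$, with $(\sigma',\sigma'')\ne0$. Then there are $u\in[c',c]$ and covectors*
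$$(y,t,s-u;\xi,\zeta_1,\sigma)\in SS(\mathcal A),\qquad(y,t,s;\xi,\zeta_1+\zeta,\sigma)\in SS(\mathcal E),\qquad\sigma>0 .$$

*Proof.* The covectors of $\mathbb C_{\{c'\le u<c\}}$ have the form $\sigma'd(u-c')+\sigma''d(u-c)$ with $\sigma',\sigma''\ge0$. Apply the estimates for noncharacteristic tensor products and proper direct images [KS, 5.4.14 and 5.4.4]. Each covector of $\mathcal B$ has the form $(\xi,\zeta_1,\sigma,-\sigma',-\sigma'')$. Here $\sigma=\sigma'+\sigma''$, and $(y,t,s-u;\xi,\zeta_1,\sigma)\in SS(\mathcal A)$ for some $u\in[c',c]$.

A covector shared with the pullback of $\mathcal E$ has $\sigma'=\sigma''=\sigma=0$. By the hypothesis it is zero. So [KS, 5.4.14] gives
$$SS(R\mathcal Hom(\mathcal B,\mathcal E))\subset SS(\mathcal E)-SS(\mathcal B).$$
The proper direct image estimate now gives the lemma. ∎

### 5.3. Proof of Proposition 5.1

*(i) $\mathcal G(\mathcal F)$ is constant in $t$.* Lemma 5.3 applies, by (5.1) and because $\mu(d\varrho)\ne0$ on $\partial B_t$. In its conclusion, (5.1) gives $\mu(y,\xi/\sigma)=\chi$. Lemma 4.3(2) and (5.1) then give $\zeta=0$.

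So, on the open set $\{\zeta\ne0\}$, the microsupport of $\mathcal G(\mathcal F)$ lies in $\{\sigma''=0\}$. By involutivity [KS, 6.5.2 and 6.5.4], this part of the microsupport is invariant under translation in $c$. It is empty where $c<c'$, hence empty. The claim follows from [KS, 5.4.5].

*(ii) $\mathcal G(\mathcal L)$ vanishes where $c<-a_0$.* Lemma 5.3 applies with $I=(-\infty,0)$, because $\overline{B_0}\subset Y^\circ$. Consider a pair of covectors as in its conclusion, scaled so that $\sigma=1$.

Since $\mathcal L$ is locally constant along $K$-orbits, $\mu(y,\xi)=\chi$. By Lemma 4.3(2), $(y,\xi)$ is the starting point of a trajectory that ends in $\mathrm{Her}_1$. By Lemma 5.2 this trajectory is a chord, and $s=-\psi(y)$.

Along the corresponding orbit in $SS(\mathcal A)$, the Liouville form $\langle\xi,dy\rangle+\zeta\,dt+ds$ vanishes. At time $1$ the height of the orbit is $-\psi(y(1))$. At time $0$ its height is therefore $\mathfrak a-\psi(y)$. Thus $u=-\mathfrak a\ge-a_0$, contradicting $u\le c<-a_0$.

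So in this region $\sigma'=\sigma''=0$ on the microsupport, and $\mathcal G(\mathcal L)$ is constant in $(c',c)$. It vanishes for $c<c'$, which proves the claim.

*(iii) Continuation of $G$.* Fix $c<-a_0$. The morphism $\mathcal A\to\mathcal A^{3s_1}$ factors through $\mathbb C_{\{y\in B_t,\ s<s_1\}}$, since $\mathcal A$ vanishes for $s\geq s_1$. For $c'\ll0$, translate by $c'$ and compose with $G$. This gives a morphism $\mathcal A^{c'}\to\mathcal F$ over all $t$. Over $t<0$ it factors through $\mathcal L$.

By (5.2), the obstruction to extending it to $\mathcal A^c$ lies in $\operatorname{Ext}^1(\mathcal B_{c',c},\mathcal F)$. By (ii), the obstruction vanishes over $t<0$. By (i), it vanishes over $\mathbb R$.

Restrict an extension to $t>1$. It is a holomorphic continuation of $G$ to the set $\{y\in B_1,\ \log|\omega|+\psi<c\}$. On the compact set $\{b=1,\ g_j=0,\ |v_j|=1\}$ we have $\psi=0$ and $G=\sum\omega^Nf_N$. Cauchy's estimates give
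$$\limsup_N N^{-1}\log\|U_N^m\|\le-c .$$
Let $c$ increase to $-a_0$. ∎

## 6. Action is bounded by volume

The next proposition, together with Proposition 5.1, proves Theorem 2.1.

**Proposition 6.1.** *For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $m$, every chord satisfies*
$$2\pi|\mathfrak a|\le m(\operatorname{Vol}(M_\beta)+\varepsilon)+C_\varepsilon.$$

In the proof, $O(1)$ denotes a bound independent of $m$ and of the chord. We now use the analytic parameter $t\in[0,m]$ of the loop.

### Step 1. Passing to the Schlesinger system

Locally, a chord is $K$-equivalent to a solution of Hamilton's equations that is holomorphic in $t$. Since $\Delta\ne0$ at the endpoints, $\Delta$ has finitely many zeros along the chord. Avoid them by small half-circles in the complex $t$-plane. By Cauchy's theorem the action does not change. The loop changes by an arbitrarily small homotopy. So we may assume that the chord lies over $Y^\circ$.

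Use the trivialization $E\cong\mathcal O(n)^2$. Write $A_j=v_jp_j$ for the residues, with $p_j$ now regarded as a covector on $\mathbb C^2$. By Liouville's theorem, the flat connection induced by (4.2) is $d+\sum A_j\,d\log(z-z_j)$.

At $b=1$, $g=0$, the formula for $\Pi$ in Lemma 4.1 shows that $\Pi$ kills constant polynomials. By $K$-invariance, the form $\xi\,dy+\sum H_i\,dz_i$ is therefore
$$d\log\Delta+\sum_jp_j\,dv_j+\sum_{i<j}\operatorname{tr}(A_iA_j)\,d\log(z_i-z_j).$$

Put $A_j^0=A_j-\theta/2$ and
$$\mathbb A=\sum_jA_j^0\,d\log(z-z_j),\qquad D_j=\sum_{k\ne j}A_k^0\,\frac{d}{dt}\log(z_j-z_k).$$
Flatness gives $\dot A_j=[A_j,D_j]$. In particular $\sum A_j$ is constant. After rescaling the $v_j$, we may assume $\dot v_j=-D_jv_j$ and $\dot p_j=p_jD_j$. Since $\operatorname{Re}\oint d\log(z_i-z_j)=0$, we obtain
$$\mathfrak a=-\sum_j\Big(\frac12\operatorname{Re}\int_0^m\operatorname{tr}(A_jD_j)\,dt+\theta\,\big[\log|v_j|\big]_0^m\Big).\tag{6.1}$$
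At both endpoints the $A_j$ are Hermitian, so $|p_j||v_j|=\theta$ there.

### Step 2. The action is a volume, up to $O(1)$

Locally $\mathbb A=g^{-1}dg$. The map $g\cdot o$ to $\mathbb H^3=SL_2(\mathbb C)/SU(2)$, where $o$ is the base point, defines a section of the associated flat $\mathbb H^3$-bundle. Let $\mathrm{vol}$ be the pullback of the hyperbolic volume form. We claim that
$$\mathrm{vol}=d\Theta,\qquad\Theta=\tfrac i4\operatorname{tr}(\mathbb A\wedge\mathbb A^*).$$

To see this, write $\mathbb A=k+h$ with $k$ anti-Hermitian and $h$ Hermitian. In terms of the Pauli matrices, $h=\frac12\sum e_a\sigma_a$, where $(e_a)$ is the pullback of an orthonormal coframe. So $\operatorname{tr}h^3=\frac{3i}2\mathrm{vol}$. Flatness gives
$$d\operatorname{tr}(kh)=\operatorname{tr}(k^2h)-\operatorname{tr}h^3.$$
The form $\mathbb A$ involves only $dz$ and $dt$, so $\operatorname{tr}\mathbb A^3=0$. The imaginary part of this identity is $3\operatorname{tr}(k^2h)=-\operatorname{tr}h^3$. Hence $d\operatorname{tr}(kh)=-2i\,\mathrm{vol}$. Since $\operatorname{tr}(kh)=\frac12\operatorname{tr}(\mathbb A\wedge\mathbb A^*)$, the claim follows.

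Fix $r_0$, depending only on the original loop, so that the tubes of radius $2r_0$ around $z_1(t),\dots,z_n(t),\infty$ are disjoint. At $\infty$ we use the coordinate $1/z$.

At each pole, the Frobenius method gives an invariant line subbundle whose fiber at the pole is an eigenline for the smallest eigenvalue $\lambda$ of the residue. There is no resonance, since $\mathrm{Res}-\lambda+l$ is invertible for $l\ge1$. Parallel transport in $t$ extends it to a flat line over the tube, smooth across the core. At $z_j$ its fiber is $\ker p_j$.

Choose an $SU(2)$-frame $u$ on the tube whose first vector spans this line. Then
$$u^{-1}\mathbb Au+u^{-1}du=\begin{pmatrix}\alpha&\eta\\0&-\alpha\end{pmatrix}.\qquad\text{Put}\quad\Upsilon=\tfrac i4\,\eta\wedge\bar\eta .$$
The flat line is a parallel point at infinity of $\mathbb H^3$. The form $\Upsilon$ is the pullback of $-\frac12$ times the area form of the horospheres centered at that point. This 2-form on $\mathbb H^3$ has norm $\frac12$ and is a primitive of the volume form.

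Let $X_r$ be $\mathbb P^1\times[0,m]$ minus the tubes of radius $r$. Let $\partial'X_r$ be the union of the tube boundaries. By Stokes' theorem,
$$I(r):=\int_{X_r}\mathrm{vol}-\int_{\partial'X_r}\Upsilon=\int_{\text{end slices}}\Theta+\int_{\partial'X_r}(\Theta-\Upsilon).$$

*Dependence on $r$.* On the end slices the residues are Hermitian, so $u$ diagonalizes them at the poles. The Frobenius series converge uniformly, because the residues range over a compact set and $\|(\mathrm{Res}-\lambda+l)^{-1}\|\le1/l$. Hence $\eta$ is uniformly bounded on the end slices. Since $d\Upsilon=\mathrm{vol}$, we get $I(r)=I(r_0)+O(1)$.

*The end slices.* The integral of $\Theta$ over either slice is
$$\pi\Big(\sum_j|A_j^0|^2+\Big|\sum_jA_j^0\Big|^2\Big)\log\frac1r+O(1).$$
The coefficient is the same at both ends, because $|A^0_j|^2=\theta^2/2$ there and $\sum A_j$ is constant. The two slices have opposite orientations, so together they contribute $O(1)$.

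*The tube at $\infty$.* As $r\to0$, the $dt$-components of $\mathbb A$ and $\eta$ tend to zero and their angular components stay bounded. So this contribution tends to zero.

*The tube at $z_j$.* Put $z=z_j+re^{i\vartheta}$. As $r\to0$, the form $\mathbb A$ tends to $iA_j^0\,d\vartheta+D_j\,dt$. On the core write $\hat D=u^{-1}D_ju$ and
$$\hat A=u^{-1}A_j^0u=\begin{pmatrix}-\theta/2&c\\0&\theta/2\end{pmatrix},\qquad\hat D+u^{-1}\dot u=\begin{pmatrix}\alpha_t&\eta_t\\0&-\alpha_t\end{pmatrix}.$$
In the limit,
$$\Theta=-\tfrac12\operatorname{Re}\operatorname{tr}(\hat A^*\hat D)\,d\vartheta\wedge dt,\qquad\Upsilon=-\tfrac12\operatorname{Re}(\bar c\,\eta_t)\,d\vartheta\wedge dt .$$
Since $u^{-1}\dot u$ is anti-Hermitian,
$$\operatorname{Re}\operatorname{tr}\big((\hat A+\hat A^*)\hat D\big)=\operatorname{Re}(-2\theta\alpha_t+\bar c\,\eta_t).$$
Therefore
$$\Theta-\Upsilon\longrightarrow\operatorname{Re}\big(\theta\alpha_t+\tfrac12\operatorname{tr}(A_jD_j)\big)\,d\vartheta\wedge dt .$$

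Define the vector $n_j$ by $p_j=\det(n_j,\cdot)$. It spans $\ker p_j$, and $\dot n_j=-D_jn_j$ because $D_j$ is traceless. So $\operatorname{Re}\alpha_t=-\frac d{dt}\log|p_j|$. Its integral is $[\log|v_j|]_0^m$, since $|p_j||v_j|=\theta$ at both ends.

Sum over $j$, let $r\to0$, and compare with (6.1). We obtain
$$|I(r_0)|=2\pi|\mathfrak a|+O(1).\tag{6.2}$$

### Step 3. Straightening

The manifold $M=M_\beta$ has toroidal boundary. By Gromov's equivalence theorem [Gr, B+], it has a real relative fundamental cycle $Z$ with
$$\|Z\|_1\le\|M\|+\varepsilon,\qquad\|\partial Z\|_1\le\varepsilon.$$
We may take its simplices to be smooth.

Let $\tilde M=S\times\mathbb R$ be the infinite cyclic cover, where $S$ is the fiber, and let $\varphi$ be the deck transformation. Then $X_{r_0}=S\times[0,m]$. We use the complex of pairs $(c,c')$, with $c\in C_k(\tilde M)$ and $c'\in C_{k-1}(\partial\tilde M)$, and with differential $\partial(c,c')=(\partial c-c',-\partial c')$.

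Let $\tilde Z$ be a simplexwise lift of $(Z,\partial Z)$. Let $c_0$ represent $S\times[0,1]$ together with its side boundary. Both project to fundamental cycles of $M$. Hence there are fixed chains $E_2,E_3,E_4$ with
$$c_0=\tilde Z+\partial E_4+(\varphi-1)E_3,\qquad\partial\tilde Z=(\varphi-1)E_2 .$$

Choose $\ell$ so that these chains lie in $S\times[-\ell,\ell]$, and take $m>2\ell$. Pull back the flat bundle, its section and the boundary lines to $\tilde M$, by a reparametrization that collapses $t\le\ell$ to $0$ and $t\ge m-\ell$ to $m$.

The functional $\langle(c,c')\rangle=\int_c\mathrm{vol}-\int_{c'}\Upsilon$ vanishes on boundaries. Therefore
$$I(r_0)=\Big\langle\sum_{i=0}^{m-1}\varphi^ic_0\Big\rangle=\Big\langle\sum_{i=0}^{m-1}\varphi^i\tilde Z\Big\rangle+\big\langle(\varphi^m-1)E_3\big\rangle .$$

Over each simplex, replace the section by the straight simplex in $\mathbb H^3$ with the same vertices. This changes the first term on the right by the value of the functional on the geodesic homotopy prisms over $(\varphi^m-1)E_2$.

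Over $E_2$, $E_3$ and their translates by $\varphi^m$, the section is pulled back from an end slice. There its derivative is uniformly bounded, because the residues range over a compact set. So the prism term and the $E_3$ term are bounded by a constant that depends only on $\beta$, $\theta$, the chosen loop and $\varepsilon$.

A straight tetrahedron has volume at most $v_3$, and a straight triangle has area at most $\pi$. Hence
$$|I(r_0)|\le m\Big(v_3(\|M\|+\varepsilon)+\frac\pi2\varepsilon\Big)+C_\varepsilon .$$
Together with (6.2), and after rescaling $\varepsilon$, this proves Proposition 6.1. ∎

This completes the proofs of Theorems 2.1, A and B.

## References

[B+] M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini, M. B. Pozzetti, *Isometric embeddings in bounded cohomology*, J. Topol. Anal. 6 (2014).

[BDKY] G. Belletti, R. Detcherry, E. Kalfagianni, T. Yang, *Growth of quantum 6j-symbols and applications to the volume conjecture*, J. Differential Geom. 120 (2022).

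[BF] D. Ben-Zvi, E. Frenkel, *Geometric realization of the Segal–Sugawara construction*, LMS Lecture Note Ser. 308 (2004).

[CM] J. Cho, J. Murakami, *Optimistic limits of the colored Jones polynomials*, J. Korean Math. Soc. 50 (2013).

[CY] Q. Chen, T. Yang, *Volume conjectures for the Reshetikhin–Turaev and the Turaev–Viro invariants*, Quantum Topol. 9 (2018).

[DK] R. Detcherry, E. Kalfagianni, *Gromov norm and Turaev–Viro invariants of 3-manifolds*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[DKY] R. Detcherry, E. Kalfagianni, T. Yang, *Turaev–Viro invariants, colored Jones polynomials, and volume*, Quantum Topol. 9 (2018).

[G] S. Garoufalidis, *Chern–Simons theory, analytic continuation and arithmetic*, Acta Math. Vietnam. 33 (2008).

[GKS] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).

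[GL] S. Garoufalidis, T. T. Q. Lê, *Asymptotics of the colored Jones function of a knot*, Geom. Topol. 15 (2011).

[Gr] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).

[GT] A. Getmanenko, D. Tamarkin, *Microlocal properties of sheaves and complex WKB*, Astérisque 356 (2013).

[GV] S. Guillermou, C. Viterbo, *The singular support of sheaves is γ-coisotropic*, arXiv:2203.12977.

[H] J. Harnad, *Quantum isomonodromic deformations and the Knizhnik–Zamolodchikov equations*, arXiv:hep-th/9406078.

[I] T. Ito, *Topological formula of the loop expansion of the colored Jones polynomials*, arXiv:1411.5418.

[K] R. Kashaev, *The hyperbolic volume of knots from the quantum dilogarithm*, Lett. Math. Phys. 39 (1997).

[Kas] C. Kassel, *Quantum Groups*, Springer, 1995.

[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[MM] H. Murakami, J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. 186 (2001).

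[MWYY] Y. Meng, B. Wu, T. Yang, Y. Yang, *On the volume conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume*, arXiv:2611.08517.

[NZ] W. Neumann, D. Zagier, *Volumes of hyperbolic three-manifolds*, Topology 24 (1985).

[O] T. Ohtsuki, *On the asymptotic expansion of the Kashaev invariant of the $5_2$ knot*, Quantum Topol. 7 (2016).

[R] N. Reshetikhin, *The Knizhnik–Zamolodchikov system as a deformation of the isomonodromy problem*, Lett. Math. Phys. 26 (1992).

[S] C. Shen, *The Chen–Yang volume conjecture for long integral fillings of fundamental shadow links*, arXiv:2609.11839.

[T] D. Tamarkin, *Microlocal condition for non-displaceability*, arXiv:0809.1584.

[Yok] Y. Yokota, *On the potential functions for the hyperbolic structures of a knot complement*, Geom. Topol. Monogr. 4 (2002).

[Yoo] S. Yoon, *On the potential functions for a link diagram*, arXiv:1810.09080.
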